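\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\eps{\varepsilon}
\def\p{\partial}
\def\dif{{\mathord{{\rm d}}}}
\def\e{{\mathrm e}}
\def\mE{{\mathbb E}}
\def\mG{{\mathbb G}}
\def\mR{{\mathbb R}}
\def\mS{{\mathbb S}}
\def\mZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\sF{{\mathscr F}}
\def\geq{\geqslant}
\def\leq{\leqslant}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks

\begin{document}

\title[Krylov--Safonov estimates for degenerate SDEs]{Krylov--Safonov estimates for degenerate SDEs driven by $\alpha$-stable processes}
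\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Krylov's $L^p$-estimate and the Krylov--Safonov H\"older estimate for degenerate stochastic differential equations with $\alpha$-stable noise, $\alpha\in(0,2]$, and merely measurable coefficients. For $\alpha=2$ we also obtain the Harnack inequality. The results cover kinetic equations, Kolmogorov chains and Carnot groups, with no restriction on the ellipticity ratio. It follows that these equations have strong Markov solutions, and that all such solutions are strong Feller.
\end{abstract}

\maketitle

\section{Introduction and Main Result}

Derivative formulas, which go back to Bismut \cite{Bi} and to Elworthy and Li \cite{EL}, turn the noise of a stochastic differential equation (SDE) into regularity of its semigroup. For rotationally invariant $\alpha$-stable noise, X. Zhang \cite{Zh1} found such a formula and deduced a gradient estimate and the strong Feller property. Later work treats multiplicative noise \cite{WXZ}, singular L\'evy measures \cite{KR,KPP} and degenerate noise under H\"ormander's condition \cite{Zh2}. All these results require regular coefficients.

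In control problems and nonlinear equations, one often knows only upper and lower bounds for the noise coefficient. For nondegenerate Brownian noise this is enough. If $\dif X_t=\sigma_t\dif W_t$ in $\mR^d$, where $\sigma$ is predictable and $\sigma,\sigma^{-1}$ are bounded, then Krylov's estimate \cite{Kr} gives
\begin{align}
\mE\int_0^\infty\e^{-t}|f(t,X_t)|\dif t\leq C\|f\|_{d+1}.\label{Cl}
\end{align}
Moreover, by the theorem of Krylov and Safonov \cite{KS}, space-time harmonic functions are H\"older continuous and satisfy the Harnack inequality. For nondegenerate stable-like jumps, H\"older estimates are proved in \cite{BL,CS}, and an estimate related to \eqref{Cl} is proved for a special class of kernels in \cite{GS}.

We are concerned with the same questions for {\it degenerate} noise. Let $L$ be a L\'evy process in $\mR^d$ with $\mE\e^{\mathrm i\xi\cdot L_t}=\e^{-t|\xi|^\alpha}$, where $\alpha\in(0,2]$. The basic model is the kinetic equation
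\begin{align}
\dif X_t=V_t\dif t,\qquad \dif V_t=b(t,X_t,V_t)\dif t+\sigma(t,X_t,V_{t-})\dif L_t.\label{Kin}
\end{align}
The proof of \eqref{Cl} rests on convexity, for which no substitute is known here. The proofs in \cite{BL,CS} use that one jump can reach any set of positive measure, whereas the jumps in \eqref{Kin} do not move the position.

For kinetic equations in {\it divergence} form there is a De Giorgi theory \cite{WZ,GIMV}, which extends to nonlocal operators satisfying a cancellation condition \cite{IS}. The generator of \eqref{Kin} is in {\it nondivergence} form. For $\alpha=2$, Abedin and Tralli \cite{AT} proved the Harnack inequality when the coefficients are continuous or the ellipticity ratio is close to one. The H\"older estimate without such a restriction is among the open problems in Silvestre's survey \cite{Si}. The same difficulty occurs on the Heisenberg group, where Guti\'errez and Tournier \cite{GT} treated ellipticity ratios close to one. To the best of our knowledge, both problems have remained open.

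We solve them together, in the following setting.
\begin{enumerate}[{\bf (H)}]
\item $\mG=\mR\times\mR^{d'}$ is a Lie group with identity $0$, and the maps $\delta_rz=(r^{k_0}z_0,\dots,r^{k_{d'}}z_{d'})$, $r>0$, are automorphisms for some $k_i\geq1$. The left invariant vector fields $A_0,A_1,\dots,A_d$ generate the Lie algebra. With $\mathrm t(z):=z_0$, for $1\leq i\leq d$ and smooth $\psi$,
\begin{gather*}
A_0\mathrm t=1,\qquad A_0(\psi\circ\delta_r)=r^2(A_0\psi)\circ\delta_r,\\
A_i\mathrm t=0,\qquad A_i(\psi\circ\delta_r)=r^{2/\alpha}(A_i\psi)\circ\delta_r.
\end{gather*}
\end{enumerate}
For \eqref{Kin} one takes $A_0=\p_t+v\cdot\nabla_x$, $A_i=\p_{v_i}$ and
$$
(t,x,v)(s,y,w)=(t+s,x+y+sv,v+w),\qquad \delta_r(t,x,v)=(r^2t,r^{2+2/\alpha}x,r^{2/\alpha}v).
$$

Under {\bf (H)} the group law is polynomial and Lebesgue measure $|\cdot|$ is bi-invariant \cite[Chapter 1]{BLU}. The time $\mathrm t$ is additive, and $\mathrm t\circ\delta_r=r^2\mathrm t$. By \cite{HS} there is a continuous function $\|\cdot\|$, positive away from $0$, such that
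$$
\|\delta_rz\|=r\|z\|,\qquad\|z^{-1}\|=\|z\|,\qquad\|zy\|\leq\|z\|+\|y\|.
$$
Put $B(z,r)=\{y:\|z^{-1}y\|<r\}$ and $B_r=B(0,r)$. Then $|B(z,r)|=r^Q|B_1|$ with $Q=\sum k_i$.

For $w\in\mR^d$ write $w\cdot A=\sum_{i=1}^dw_iA_i$. Let $\mS$ be the unit sphere of $\mR^d$ with normalized measure $\dif\theta$. For $\theta\in\mS$, set $\cD_\theta=(\theta\cdot A)^2$ if $\alpha=2$, and
$$
\cD_\theta\psi(z)=\int_0^\infty\big(\psi(z\e^{s\theta\cdot A})+\psi(z\e^{-s\theta\cdot A})-2\psi(z)\big)\frac{\dif s}{s^{1+\alpha}}\quad\text{if }\alpha<2.
$$
Fix any $\Lambda\geq1$, and define
$$
\cK=\{a\in L^\infty(\mS):\Lambda^{-1}\leq a\leq\Lambda\},\qquad \cL_a=A_0+\int_\mS a(\theta)\cD_\theta\,\dif\theta .
$$

\begin{definition}
A c\`adl\`ag adapted $\mG$-valued process $Z$, continuous if $\alpha=2$, is called admissible if $\mathrm t(Z_t)=\mathrm t(Z_0)+t$ and there are progressively measurable $a_t(\theta)\in[\Lambda^{-1},\Lambda]$ and $b_t\in\mR^d$, with $|b_t|\leq\Lambda1_{\{\alpha>1\}}$, such that
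\begin{align}
\psi(Z_t)-\int_0^t(\cL_{a_s}+b_s\cdot A)\psi(Z_s)\dif s\ \text{ is a martingale for all }\psi\in C_c^\infty(\mG).\label{Dy}
\end{align}
\end{definition}

If $\sigma,\sigma^{-1}$ and $b$ are bounded, and $b=0$ when $\alpha\leq1$, then $(t,X_t,V_t)$ in \eqref{Kin} is admissible for some $\Lambda$. Indeed, in polar coordinates the coefficient corresponding to $\sigma$ is
\begin{align}
a(\theta)=c_{d,\alpha}|\det\sigma|^{-1}|\sigma^{-1}\theta|^{-d-\alpha}.\label{Sig}
\end{align}
This remains true when $\sigma$ and $b$ are arbitrary predictable processes with these bounds.

Let $\tau_D$ be the exit time from an open set $D$. For bounded $D$, we call a bounded Borel function $u$ on $\mG$ a {\it solution in $D$ with source $f$} if for each $z\in D$ there is an admissible $Z$ with $Z_0=z$ and
\begin{align}
u(z)=\mE\Big(u(Z_\tau)+\int_0^\tau f(Z_s)\dif s\Big)\quad\text{for all stopping times }\tau\leq\tau_D.\label{Sol}
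\end{align}
This includes classical solutions of $(\cL_{a(z,\cdot)}+b(z)\cdot A)u=-f$ with measurable coefficients, as we show in Theorem \ref{SF}. Finally, let $\cR(z,D)$ be the set of endpoints of paths in $D$ that start at $z$ and consist of finitely many forward integral arcs of $A_0$ and of the fields $w\cdot A$. By Krener's theorem \cite{Kre}, the bracket condition implies that $\cR(z,D)$ has nonempty interior.

\begin{theorem}\label{Main}
Let $\alpha\in(0,2]$, $\Lambda\geq1$ and assume {\bf (H)}. There are $p\in(Q,\infty)$ and $\beta,C>0$, depending only on these data, with the following properties.
\begin{enumerate}[(i)]
\item For every admissible $Z$ and every Borel function $f$ on $\mG$,
\begin{align}
\mE\int_0^\infty\e^{-t}|f(Z_t)|\dif t\leq C\|f\|_p.\label{Kry}
\end{align}
\item If $u$ is a solution in $B_1$ with source $f$, then
$$
|u(z)-u(z')|\leq C\|z^{-1}z'\|^\beta\big(\|u\|_\infty+\|f\|_p\big),\qquad z,z'\in B_{1/2}.
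$$
\item Let $D$ be bounded and open, $z\in D$, and let $K$ be a compact subset of the interior of $\cR(z,D)$. There are $\eps,C'>0$, depending also on $z,D,K$, such that every solution $u\geq0$ in $D$ with source $0$ satisfies
$$
\Big(\int_Ku^\eps\Big)^{1/\eps}\leq C'u(z),\qquad\text{and}\qquad\sup_Ku\leq C'u(z)\ \text{ if }\alpha=2.
$$
\end{enumerate}
\end{theorem}

\begin{remark}
For $\alpha<2$ the full Harnack inequality fails for kinetic equations even with constant coefficients \cite{KW}. Our jump kernels have the form $a(z,w/|w|)|w|^{-d-\alpha}$, which includes those of the SDEs. We do not treat coefficients depending also on $|w|$, or general nonhomogeneous H\"ormander fields. The constants come from compactness and are not explicit.
\end{remark}

Here is the idea of the proof. Sample a point from the occupation measure $\mu$ of $Z$, together with the coefficient in use at that moment, and observe the point at resolution $2^{-n}$. The conditional means of the coefficient form a bounded martingale in $n$. Its squared increments therefore have a bounded sum over all scales, however rough the coefficient is. Where these increments are small, $\mu$ almost solves an equation with constant coefficients, and a Liouville theorem forces it to be almost uniform. We turn this into a bound for the entropy of $\mu$, which replaces the convexity argument. The Liouville theorem, a classical consequence of gradient estimates, is the only information needed about constant coefficients.

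Two earlier ideas are related to this argument. De Philippis and Rindler \cite{DR} froze the coefficient of a measure satisfying a PDE to prove, qualitatively, its absolute continuity. Fefferman, Kenig and Pipher \cite{FKP} described quantitative absolute continuity by square sums over scales. The passage from the entropy bound to Theorem \ref{Main} follows the general schemes of \cite{KS} and \cite{FS}.

Section 2 contains the entropy estimate, and Section 3 derives Theorem \ref{Main} from it. Section 4 gives the application to SDEs with measurable coefficients, and examples.

\section{Entropy estimate for occupation measures}

We use two elementary properties throughout. First, left translates of admissible processes are admissible. Moreover, if $\tau$ is a stopping time and $r\in(0,1]$ is $\sF_\tau$-measurable, then on $\{\tau<\infty\}$,
\begin{align}
t\mapsto\delta_{1/r}(Z_\tau^{-1}Z_{\tau+r^2t})\ \text{ is admissible conditionally on }\sF_\tau.\label{Sc}
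\end{align}
Indeed, $\cL_a$ is left invariant and homogeneous of degree $2$, and $b$ is replaced by $r^{2-2/\alpha}b$. Conditioning is justified as usual, since \eqref{Dy} amounts to countably many identities for the law of $(Z,a,b)$.

Second, let $Z_0=0$. Apply \eqref{Dy} to $\psi\circ\delta_{1/r}$, where $\psi\in C_c^\infty(B_1)$ and $\psi(0)=1$. This gives
\begin{align}
P(\tau_{B_r}\leq t)\leq Ct(r^{-2}+r^{-1}),\qquad\text{hence}\qquad\mE\sup_{s\leq t}\|Z_s\|^{1/2}\leq C(1+t).\label{Ex}
\end{align}
Also $\tau_{B_r}\leq T_1r^2$, where $T_1=\sup_{B_1}|\mathrm t|$.

In this section $Z$ is admissible and starts at $0$. Define
$$
\mu(E)=\mE\int_0^\infty\e^{-t}1_E(Z_t)\dif t,\qquad\mu^\theta(E)=\mE\int_0^\infty\e^{-t}a_t(\theta)1_E(Z_t)\dif t.
$$
Our goal is the following estimate.

\begin{theorem}\label{Ent}
There is a constant $C$, independent of $Z$, such that $\mu(E)\leq C/\log(1/|E|)$ for all Borel sets $E$ with $|E|<1/2$.
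\end{theorem}

The proof needs four lemmas. The first two concern constant coefficients.

\begin{lemma}\label{Lio}
Let $a\in\cK$. Suppose that $U\in C^\infty(\mG)$ and $|U(z)|\leq C_\eps(1+\|z\|)^\eps$ for every $\eps>0$. If $\cL_aU=0$ or $\cL_a^*U=0$, then $U$ is constant.
\end{lemma}

\begin{proof}
The adjoint $\cL_a^*$ is obtained by replacing $A_0$ with $-A_0$. After reversing the time coordinate this preserves {\bf (H)}, so we may assume $\cL_aU=0$. Let $Z$ be the L\'evy process in $\mG$ with generator $\cL_a$ (see \cite[Chapter 1]{Li}). Then $\mu$ is the law of $Z_T$, where $T$ is an independent exponential time of mean one.

{\it Step 1: $\mu$ has a nonzero absolutely continuous part.} If $\alpha=2$, then $(1-\cL_a^*)\mu=0$ away from $0$, and $\mu(\{0\})=0$. So H\"ormander's theorem \cite{Ho} applies.

Let $\alpha<2$. For $g=(g_0,\dots,g_M)\in\mG^{M+1}$ consider the polynomial map
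$$
F_g(w_1,\dots,w_M)=g_0\e^{w_1\cdot A}g_1\cdots\e^{w_M\cdot A}g_M .
$$
Its values lie in a hyperplane on which $\mathrm t$ is constant. Let $\mathcal O$ be the open set of $g$ for which $F_g$ has rank $d'$ somewhere, and hence almost everywhere. We claim that, for some $M$, it contains a point $(\e^{s_0A_0},\dots,\e^{s_MA_0})$ with all $s_i>0$.

The vectors $\mathrm{Ad}(h)A_i$, $h\in\mG$, $1\leq i\leq d$, span the ideal generated by $A_1,\dots,A_d$, which has dimension $d'$. As they are polynomial in $h$, the same is true when $h$ ranges over any nonempty open set. Since $\cR(0,\mG)$ has interior, we can choose successively $h_1\in\cR(0,\mG)$ and $h_{k+1}\in h_k\cR(0,\mG)$ so that finitely many vectors $\mathrm{Ad}(h_k)A_i$ span this ideal. Write the path through $h_1,h_2,\dots$ as a product of exponentials, and insert a factor $\e^{w\cdot A}$ with $w=0$ at each $h_k$. The derivatives in these variables, translated to the identity from the right, are the vectors $\mathrm{Ad}(h_k)A_i$. This proves the claim with $s_i\geq0$, and openness gives $s_i>0$.

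Now separate the jumps $w$ of $Z$ with $|w|>\epsilon$. On the event that exactly $M$ of them occur before $T$, we have $Z_T=F_g(w_1,\dots,w_M)$. Here the $w_i$ have densities and are independent of each other and of $g$. The $g_i$ are increments of the process without these jumps, over intervals whose lengths have a positive joint density. That process converges to $t\mapsto\e^{tA_0}$ as $\epsilon\to0$. So for small $\epsilon$, the event that there are $M$ jumps and $g\in\mathcal O$ has positive probability. On this event, the conditional law of $Z_T$ given $g$ is absolutely continuous on $\{\mathrm t=T\}$. Since $T$ has a density, Step 1 follows from Fubini's theorem.

{\it Step 2.} By Step 1 and continuity of translations in $L^1$, there are $c,r_0>0$ with the following property. For $\|y\|\leq r_0$ one can couple $\xi,\xi'$, both of law $\mu$, so that $P(\xi=y\xi')\geq c$.

By \eqref{Ex}, the local martingale $U(zZ_t)$ is a martingale. Since $\delta_rZ_t$ and $Z_{r^2t}$ have the same law, $U(z)=\mE U(z\delta_r\xi)$ for all $r>0$. Put $M_\eps=\sup_{R\geq1}R^{-\eps}\osc_{B_R}U<\infty$. For $R\geq1$ and $z,z'\in B_R$, use the coupling with $r=2R/r_0$ and $y=\delta_{1/r}(z^{-1}z')$. For $\eps\leq1/4$, the Cauchy--Schwarz inequality, Jensen's inequality and \eqref{Ex} give
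\begin{align*}
|U(z)-U(z')|&\leq M_\eps R^\eps\,\mE\Big[\big(1+2r_0^{-1}(\|\xi\|+\|\xi'\|)\big)^\eps1_{\{\xi\neq y\xi'\}}\Big]\\
&\leq M_\eps R^\eps(1-c)^{1/2}C^\eps.
\end{align*}
Thus $M_\eps=0$ for small $\eps$.
\end{proof}

We next introduce the averaging kernels. Write $\varphi*\psi(y)=\int\varphi(u)\psi(u^{-1}y)\dif u$. Let $q(y)=c\e^{-\|y\|}$ be a probability density, and let $q_n=2^{nQ}q\circ\delta_{2^n}$ for $n\in\mZ$. Take independent $\xi_i$ with density $q$. For $m<n\leq\infty$, let $q_{m,n}$ be the density of the ordered product $\prod_{m\leq i<n}\delta_{2^{-i}}\xi_i$, and put $\pi_m=q_{m,\infty}$. Then
\begin{align}
\pi_m=q_{m,n}*\pi_n\quad(n<\infty),\qquad C^{-1}q_m\leq q_{m,n}\leq Cq_m.\label{Cmp}
\end{align}
To see the bounds, write $q_{m,n}(y)=\mE q_m(yu^{-1})$, where $u$ is the product of the factors with $i>m$. We have
$$
|\log q_m(yu^{-1})-\log q_m(y)|\leq2^m\|u\|\leq\sum_{i\geq1}2^{-i}\|\xi_{m+i}\|,
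$$
and the exponential of the last sum is integrable.

For $\varphi\in L^1$ put $\Delta_0\varphi=\varphi$ and $\Delta_j\varphi=\varphi-\varphi*q_{j-1}$, $j\geq1$. Telescoping gives
\begin{align}
\varphi=\sum_{j\geq0}\Delta_j\varphi*\pi_j\quad\text{in }L^1.\label{Dec}
\end{align}
Let $l(y)$ be the least integer $l\geq1$ with $\|y\|\leq2^l$. Let $\cX\subset L^1$ be the Banach space with norm
$$
\|\varphi\|_\cX=\sum_{j\geq0}\int|\Delta_j\varphi(y)|(j+l(y))^5\dif y.
$$
Let $\cC$ be the class of $\varphi$ such that, for some $\gamma\in(0,1]$,
$$
[\varphi]_\gamma:=\int|\varphi(y)|(1+\|y\|)^\gamma\dif y+\sup_{u\neq0}\|u\|^{-\gamma}\int|\varphi(yu)-\varphi(y)|\dif y<\infty.
$$
The integral of $|\Delta_j\varphi|$ over $\{l(y)=l\}$ is bounded both by $2\|\varphi\|_1$ and by $C2^{-\gamma(j\vee l)}[\varphi]_\gamma$. Hence
\begin{align}
\|\varphi\|_\cX\leq C_{\gamma,\eps}\|\varphi\|_1^{1-\eps}[\varphi]_\gamma^\eps,\qquad\eps\in(0,1].\label{Int}
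\end{align}
Let $\gamma_0=1/\max k_i$. For $\|u\|\leq1$ we have $\|zuz^{-1}\|\leq C(1+\|z\|)\|u\|^{\gamma_0}$, by smoothness of the group law if $\|z\|\leq1$ and by dilation otherwise. So the right translate $\varphi^z(y)=\varphi(yz^{-1})$ satisfies
\begin{align}
[\varphi^z]_{\gamma\gamma_0}\leq C(1+\|z\|)^\gamma[\varphi]_\gamma.\label{Tr}
\end{align}
In particular $\pi_m=\int q_m^z\pi_{m+1}(z)\dif z$ and its left translates belong to $\cC$. Likewise $\sup_\theta[\cD_\theta\psi]_{\gamma_0}<\infty$ for $\psi\in C_c^\infty$; when $\alpha<2$, split the integral defining $\cD_\theta$ at $s=1$. Since $\theta\mapsto\cD_\theta\psi$ is continuous into $L^1$, it is continuous into $\cX$ by \eqref{Int}.

\begin{lemma}\label{App}
Let $\varphi\in\cC$ with $\int\varphi=0$, and let $\eta>0$. There is a finite set $\Psi\subset C_c^\infty(\mG)$ and a weak$^*$ Borel map $\cK\ni a\mapsto\psi_a\in\Psi$ such that $\|\varphi-\cL_a\psi_a\|_\cX<\eta$ for all $a\in\cK$.
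\end{lemma}

\begin{proof}
Fix $a$, and let $\ell\in\cX^*$ vanish on $\cL_aC_c^\infty$. For $\chi\in C_c^\infty$ put $U(z)=\ell(\chi^z)$. This function is smooth, and by \eqref{Int} and \eqref{Tr} it has the growth required in Lemma \ref{Lio}. For $g\in\cC$ the integral $\chi*g=\int\chi^zg(z)\dif z$ converges in $\cX$, so $\ell(\chi*g)=\int Ug$. By left invariance,
$$
\int U\cL_a\psi=\ell(\chi*\cL_a\psi)=\ell(\cL_a(\chi*\psi))=0,\qquad\psi\in C_c^\infty.
$$
Thus $\cL_a^*U=0$, so $U$ is constant and $\ell(\chi*\varphi)=0$. Let $\chi$ run through an approximate identity. Then $\chi*\varphi\to\varphi$ in $L^1$ with $[\chi*\varphi]_\gamma$ bounded, and \eqref{Int} gives $\ell(\varphi)=0$.

By the Hahn--Banach theorem there is $\psi\in C_c^\infty$ with $\|\varphi-\cL_a\psi\|_\cX<\eta$. Since $\theta\mapsto\cD_\theta\psi$ is continuous into $\cX$, the map $a\mapsto\cL_a\psi$ is continuous from $\cK$, with the weak$^*$ topology, into $\cX$. So the same $\psi$ works in a neighbourhood of $a$. The lemma follows because $\cK$ is compact.
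\end{proof}

We return to a general admissible process. For a finite measure $\nu$ put
$$
T_n^\varphi\nu(z)=2^{nQ}\int\varphi\big(\delta_{2^n}(z^{-1}y)\big)\nu(\dif y),
$$
and define
$$
f_n=T_n^{\pi_0}\mu,\qquad a_n(z,\theta)=\frac{T_n^{\pi_0}\mu^\theta(z)}{f_n(z)},\qquad H_n=\int f_n\log f_n.
$$
Then $a_n(z,\cdot)\in\cK$, and $f_n$ is a positive bounded probability density. From \eqref{Ex} and the inequality $-u\log u\leq us+\e^{-s}$, with $s=\|z\|^{1/2}$, we see that $H_n$ is finite and
\begin{align}
H_0\leq C,\qquad\int f_n\log^+f_n\leq H_n+C\quad(n\geq0).\label{Neg}
\end{align}

We measure fluctuations by
$$
\Xi(h,f)=\frac{h^2}{f+|h|},\qquad h\in\mR,\ f>0.
$$
This function is even and convex in $h$, and $\Xi(ch,f)\leq(c\vee c^2)\Xi(h,f)$ for $c\geq0$. Thus, for a positive measure $\nu$ of mass $m$,
\begin{align}
\Xi\Big(\int h\,\dif\nu,f\Big)\leq(1\vee m)\int\Xi(h,f)\dif\nu.\label{Jen}
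\end{align}
We also have $\Xi(h,f)\leq|h|\wedge(h^2/f)$ and $\Xi(f'-f,f)\leq4(\sqrt{f'}-\sqrt f)^2$.

Fix $N\geq1$ and put $S=1+H_N-H_0$. Below, $\sum_n$ means $\sum_{n=0}^{N-1}$, and no constant depends on $Z$ or $N$. Given $n\in\mZ$, $j\geq0$, $y,z\in\mG$ and $\theta\in\mS$, we abbreviate
$$
z'=z\delta_{2^{-n}}y,\quad f=f_n(z),\quad f'=f_{n+j}(z'),\quad a=a_n(z,\theta),\quad a'=a_{n+j}(z',\theta).
$$

\begin{lemma}\label{Mul}
(i) We have $f'\leq C_02^{jQ}\e^{\|y\|}f$.

(ii) For all $n\in\mZ$,
$$
0\leq H_{n+1}-H_n\leq C\iint q(y)(1+\|y\|)\,\Xi\big(f_{n+1}(z')-f_n(z),f_n(z)\big)\dif z\dif y\leq C.
$$

(iii) There are functions $G_{n,j,l}\geq0$ with $\sum_n\int G_{n,j,l}\leq C(j+l)^2S$ such that
$$
\int w(z)(\sqrt{f'}-\sqrt f)^2\dif z\leq C\int w\,G_{n,j,l(y)}
$$
for every $w\geq0$ satisfying $w(z)\leq\e\, w(\zeta)$ whenever $\|\zeta^{-1}z\|\leq2^{l(y)-n}$.

(iv) For every $\theta$ and $k\geq1$,
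\begin{gather*}
\sum_n\iint q_{n-k}(\zeta^{-1}z)\big(a-a_{n-k}(\zeta,\theta)\big)^2f\,\dif z\dif\zeta\leq Ck,\\
\sum_n\int(a'-a)^2(f\wedge f')\dif z\leq C(j+l(y)).
\end{gather*}
\end{lemma}

\begin{proof}
(i) By \eqref{Cmp}, $f_n(z)$ is comparable to $\int q_n(z^{-1}u)\mu(\dif u)$. Now use that $q_{n+j}(z'^{-1}u)\leq2^{jQ}\e^{\|y\|}q_n(z^{-1}u)$.

(ii) For $m<n$ we have $f_m(\zeta)=\int q_{m,n}(\zeta^{-1}z)f_n(z)\dif z$, and the same relation holds between $a_mf_m$ and $a_nf_n$. Put $\Phi(u,v)=u\log(u/v)-u+v$ and $\cV_n(\theta)=\int a_n(z,\theta)^2f_n(z)\dif z\leq\Lambda^2$. Then
\begin{align}
H_n-H_m&=\iint q_{m,n}(\zeta^{-1}z)\Phi(f_n(z),f_m(\zeta))\dif z\dif\zeta,\label{HH}\\
\cV_n(\theta)-\cV_m(\theta)&=\iint q_{m,n}(\zeta^{-1}z)\big(a_n(z,\theta)-a_m(\zeta,\theta)\big)^2f_n(z)\dif z\dif\zeta.\label{VV}
\end{align}
Moreover,
$$
(\sqrt u-\sqrt v)^2\leq\Phi(u,v)\leq4\big(1+\log^+(u/v)\big)\Xi(u-v,v),
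$$
where the upper bound is checked separately for $u\leq2v$ and $u>2v$. So (ii) follows from \eqref{HH}, (i) and $\Xi(h,f)\leq|h|$.

(iii) Put $h_{m,n}(\zeta)=\int q_m(\zeta^{-1}z)(\sqrt{f_n(z)}-\sqrt{f_m(\zeta)})^2\dif z$, and let $G_{n,j,l}=h_{n-l,n}+h_{n-l,n+j}$. By \eqref{Cmp}, \eqref{HH} and (ii),
$$
\sum_n\int G_{n,j,l}\leq C\sum_n(H_{n+j}-H_{n-l})\leq C(j+l)(H_{N+j}-H_{-l})\leq C(j+l)^2S.
$$
Let $m=n-l(y)$, so that $\|z^{-1}z'\|\leq2^{-m}$. Average the inequality
$$
(\sqrt{f'}-\sqrt f)^2\leq2\big(\sqrt{f'}-\sqrt{f_m(\zeta)}\big)^2+2\big(\sqrt f-\sqrt{f_m(\zeta)}\big)^2
$$
over $\zeta\in B(z,2^{-m})$. For such $\zeta$ we have $w(z)\leq\e\,w(\zeta)$ and
$$
|B_{2^{-m}}|^{-1}\leq C\big(q_m(\zeta^{-1}z)\wedge q_m(\zeta^{-1}z')\big).
$$
Multiply by $w(z)$ and integrate. Since $z\mapsto z'$ preserves Lebesgue measure, we obtain (iii).

(iv) The first bound follows by summing \eqref{VV} with $m=n-k$. For the second, average
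$$
(a'-a)^2(f\wedge f')\leq2(a'-a_m(\zeta,\theta))^2f'+2(a-a_m(\zeta,\theta))^2f
$$
as in (iii). The integral in $z$ is then at most $C(\cV_{n+j}(\theta)-\cV_{n-l(y)}(\theta))$, and we sum over $n$.
\end{proof}

Note that the bounds in (iv) do not involve $S$. The next lemma uses the equation for $\mu$ to exploit this. Put
$$
I(\varphi)=\sum_n\int\Xi(T_n^\varphi\mu,f_n)\dif z.
$$

\begin{lemma}\label{Key}
If $\varphi\in\cC$ and $\int\varphi=0$, then $I(\varphi)\leq C\eta S+C_{\varphi,\eta}$ for every $\eta\in(0,1)$, with $C$ independent of $\eta$.
\end{lemma}

\begin{proof}
By \eqref{Dy}, for $\psi\in C_c^\infty$,
$$
\mu(A_0\psi)+\int_\mS\mu^\theta(\cD_\theta\psi)\dif\theta=\mu(\psi)-\psi(0)-\mE\int_0^\infty\e^{-t}(b_t\cdot A)\psi(Z_t)\dif t.
$$
Apply this to $2^{nQ}\psi(\delta_{2^n}(z^{-1}\cdot))$ and divide by $4^n$. We find that
$$
R_n^\psi:=T_n^{A_0\psi}\mu+\int_\mS T_n^{\cD_\theta\psi}\mu^\theta\dif\theta
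$$
satisfies
\begin{align}
\|R_n^\psi\|_1\leq C_\psi\big(4^{-n}+1_{\{\alpha>1\}}4^{-n(1-1/\alpha)}\big).\label{Rem}
\end{align}

Take $\Psi$ from Lemma \ref{App}, and an integer $k\geq1$ to be chosen below. We freeze the coefficient at the coarser scale $n-k$. For $\zeta\in\mG$ put
$$
w_\zeta(z)=q_{n-k}(\zeta^{-1}z),\qquad\bar a=a_{n-k}(\zeta,\cdot),\qquad\psi=\psi_{\bar a},\qquad g=\varphi-\cL_{\bar a}\psi.
$$
Then $\int w_\zeta(z)\dif\zeta=1$, $\int g=0$ and $\|g\|_\cX<\eta$. By \eqref{Dec}, $T_n^\varphi\mu(z)=J_1+J_2+J_3$ for almost every $z$, where $J_3=R_n^\psi(z)$ and
\begin{align*}
J_1&=T_n^g\mu(z)=\sum_j\int\Delta_jg(y)(f'-f)\dif y,\\
J_2&=\int_\mS T_n^{\cD_\theta\psi}\big(\bar a(\theta)\mu-\mu^\theta\big)(z)\dif\theta
=\sum_j\int_\mS\int\Delta_j\cD_\theta\psi(y)\,(\bar a(\theta)-a')f'\,\dif y\dif\theta.
\end{align*}
By \eqref{Jen}, $I(\varphi)\leq3(I_1+I_2+I_3)$, where
$$
I_i=\sum_n\iint w_\zeta(z)\Xi(J_i,f)\dif z\dif\zeta.
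$$
Since $\Psi$ is finite, \eqref{Rem} gives $I_3\leq C_{\varphi,\eta}$. For the other terms we use the envelope
$$
W_j(y,\theta)=|\Delta_j\varphi(y)|+\sum_{\psi\in\Psi}\big(|\Delta_jA_0\psi(y)|+\Lambda|\Delta_j\cD_\theta\psi(y)|\big).
$$
It does not depend on $n,k,\zeta$. It satisfies $|\Delta_jg(y)|\leq\int_\mS W_j(y,\theta)\dif\theta$ and
\begin{align}
\sum_j\int_\mS\int W_j(y,\theta)(j+l(y))^5\dif y\dif\theta<\infty.\label{Env}
\end{align}

{\it Estimate of $I_1$.} As $\sum_j\|\Delta_jg\|_1\leq1$, \eqref{Jen} gives
$$
\Xi(J_1,f)\leq4\sum_j\int|\Delta_jg(y)|(\sqrt{f'}-\sqrt f)^2\dif y.
$$
On a shell $\{l(y)=l\}$ with $l\leq k$, apply Lemma \ref{Mul}(iii) with $w=w_\zeta$, for fixed $\zeta$. The integral of $|\Delta_jg|$ over this shell is at most $\eta(j+l)^{-5}$, whatever $\zeta$ is. So these shells contribute at most
$$
C\eta\sum_{j,l}(j+l)^{-5}\sum_n\iint w_\zeta G_{n,j,l}\,\dif z\dif\zeta\leq C\eta S\sum_{j,l}(j+l)^{-3}\leq C\eta S.
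$$
On $\{l(y)>k\}$ use the envelope, integrate out $\zeta$, and apply Lemma \ref{Mul}(iii) with $w=1$. This part is at most
$$
CS\sum_j\int_\mS\int_{\{l(y)>k\}}W_j(y,\theta)(j+l(y))^2\dif y\dif\theta.
$$
By \eqref{Env} we can fix $k=k(\varphi,\eta)$ so that it is at most $\eta S$.

{\it Estimate of $I_2$.} By \eqref{Jen},
$$
\Xi(J_2,f)\leq C_{\varphi,\eta}\sum_j\int_\mS\int W_j(y,\theta)\,\Xi\big((\bar a(\theta)-a')f',f\big)\dif y\dif\theta.
$$
Let $M\geq4$. If $f'\leq Mf$, then
$$
\Xi\big((\bar a(\theta)-a')f',f\big)\leq M^2(\bar a(\theta)-a')^2(f\wedge f')\leq2M^2\big((\bar a(\theta)-a)^2f+(a'-a)^2(f\wedge f')\big).
$$
By Lemma \ref{Mul}(iv) and \eqref{Env}, this case contributes at most $C_{\varphi,\eta}M^2$ to $I_2$. If $f'>Mf$, then
$$
\Xi\big((\bar a(\theta)-a')f',f\big)\leq\Lambda f'\leq4\Lambda(\sqrt{f'}-\sqrt f)^2.
$$
By Lemma \ref{Mul}(i), this case occurs only if $C_02^{jQ}\e^{\|y\|}>M$. So by Lemma \ref{Mul}(iii) with $w=1$, it contributes at most
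$$
C_{\varphi,\eta}S\sum_j\int_\mS\int1_{\{C_02^{jQ}\e^{\|y\|}>M\}}W_j(y,\theta)(j+l(y))^2\dif y\dif\theta.
$$
By \eqref{Env}, this is at most $\eta S$ for a large $M=M(\varphi,\eta)$.
\end{proof}

{\bf Proof of Theorem \ref{Ent}}: Put $\varphi_y=\pi_1(y^{-1}\cdot)-\pi_0$. This function belongs to $\cC$, has integral zero, and satisfies $T_n^{\varphi_y}\mu(z)=f_{n+1}(z')-f_n(z)$. By Lemma \ref{Mul}(ii) and (iii),
$$
S-1\leq C\int q(y)(1+\|y\|)I(\varphi_y)\dif y,\qquad I(\varphi_y)\leq C\,l(y)^2S.
$$
Suppose that $S\to\infty$ along some sequence of pairs $(Z,N)$. By Lemma \ref{Key}, $I(\varphi_y)/S\to0$ for each $y$. Dividing by $S$ and using dominated convergence, we get $1\leq0$. Hence $S$ is bounded, and by \eqref{Neg},
$$
\sup_{Z,N}\int f_N\log^+f_N\leq C.
$$
Since $f_N(z)\dif z\to\mu$ weakly, every open set $E$ satisfies
$$
\mu(E)\leq\varliminf_{N\to\infty}\int_Ef_N\leq M|E|+\frac C{\log M},\qquad M>1.
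$$
Take $M=|E|^{-1/2}$, and pass to Borel sets by outer regularity.\qed

\section{Proof of Theorem \ref{Main}}

We say that $Z$ {\it reaches $E$ inside $D$ with probability $c$} if $P(Z_\tau\in E,\ \tau<\tau_D)\geq c$ for some stopping time $\tau\leq\tau_D$. We first need a support lemma which is uniform over admissible processes. The barrier in its proof is of the kind used by Bony \cite{Bo}.

\begin{lemma}\label{Sup}
Let $D$ be open, $y\in\cR(z,D)$, and let $O$ be a neighbourhood of $y$. There is $c>0$ such that every admissible process started in $B(z,c)$ reaches $O$ inside $D$ with probability $c$.
\end{lemma}

\begin{proof}
It suffices to treat processes started exactly at $z$: shrink $D$ and $O$, and use left translations close to the identity. By \eqref{Sc} and induction, we may also assume that $z=0$ and that the path is a single arc.

{\it An arc of $w\cdot A\neq0$}, ending at $y=\e^{w\cdot A}$. If $\alpha<2$, take $0\leq\psi\in C_c^\infty(O\cap D)$, positive at $y$ and vanishing near $0$. On a small ball $B_r\subset D$ we have $(\cL_a+b\cdot A)\psi\geq c>0$ for all $a,b$. So $\mE\psi(Z_{\tau_{B_r}})\geq c\,\mE\tau_{B_r}$, which is bounded below by \eqref{Ex}.

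If $\alpha=2$, choose coordinates $(s,y')$ near the arc in which $w\cdot A=\p_s$ and the arc is $[0,1]\times\{0\}$. Put $g=\epsilon(s+\epsilon)-|y'|^2$ and $D'=\{g>0,\ s<1\}$. For small $\epsilon$, the closure of $D'$ lies in $D$ and its face $\{s=1\}$ lies in $O$. Since $(w\cdot A)g=\epsilon$, for large $M$ we have
$$
(\cL_a+b\cdot A)\e^{Mg}\geq(c\epsilon^2M^2-CM)\e^{Mg}\geq0\quad\text{in }D'.
$$
The bounded function $\e^{Mg}-1$ is positive at $0$ and vanishes on the rest of $\p D'$. Optional stopping therefore bounds from below the probability of exit through $\{s=1\}$.

{\it An arc of $A_0$}, ending at $y=\e^{sA_0}$. Let $\mathfrak h$ be the Lie algebra generated by $A_1,\dots,A_d$. Let $\mathfrak j$ be the span of the brackets of length at least two that involve $A_0$. These brackets have degree greater than $2$. The space $\mathfrak i=\mR A_0+\mathfrak j$ is an ideal, and $\mathfrak i+\mathfrak h$ is the whole Lie algebra. So the product map $\exp\mathfrak i\times\exp\mathfrak h\to\mG$ is open and onto.

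Thus each point of a bounded subset of $\{\mathrm t=1\}$ can be written $\e^{A_0+\xi}h$, with $\xi\in\mathfrak j$ and $h\in\exp\mathfrak h$ bounded. By Chow's theorem and dilation, it can be joined to $\e^{A_0+\xi}$ by arcs of the fields $w\cdot A$ within a fixed bounded set.

Run $Z$ for time one, use \eqref{Ex}, and then apply the first case with a finite cover. We find a bounded open set $D_1$ with the following property. For every $\epsilon>0$, each admissible process from $0$ reaches
$$
\{\e^{A_0+\xi+\xi'}:\xi\in\mathfrak j,\ |\xi|\leq C,\ |\xi'|\leq\epsilon\}
$$
inside $D_1$ with probability $c(\epsilon)>0$. Apply this $M$ times in succession, rescaled by \eqref{Sc} with $r^2=s/M$, and with $\epsilon=r^3$. With probability at least $c(\epsilon)^M$, all $M$ increments have the form $\exp(r^2A_0+o(r^2))$, and the intermediate increments lie in $\delta_rD_1$. For large fixed $M$ such a path is uniformly close to the arc, by convergence of Euler's scheme for $A_0$.
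\end{proof}

\begin{lemma}\label{Den}
There are $\eta,\kappa\in(0,1)$, $g\in\mG$ and $R\geq\|g\|+2$ with the following property. Let $r\leq1$, and let $E$ be a Borel set with $|B(z,r)\setminus E|\leq\eta|B_r|$. Then every admissible process
\begin{enumerate}[(a)]
\item started in $B(z,r/2)$ reaches $E$ inside $B(z,r)$ with probability $1/2$;
\item started in $B(z\delta_rg,2r)$ reaches $E$ inside $B(z,Rr)$ with probability $2\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
By translation and scaling, let $z=0$ and $r=1$. Take a compact $F\subset E$ with $|B_1\setminus F|\leq2\eta|B_1|$. By \eqref{Ex}, a process started in $B_{1/2}$ stays in $B_1$ up to a fixed time $t_0>0$ with probability at least $3/4$. If it also avoids $F$ until then, it spends the whole interval $[0,t_0]$ in $B_1\setminus F$. By Theorem \ref{Ent} and Markov's inequality, this has probability at most $1/4$ for small $\eta$. This proves (a).

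The set $\cR(0,\mG)^{-1}$ is dilation invariant and has interior, so it contains a closed ball $\overline{B(g,2)}$. By Lemma \ref{Sup} and compactness, processes started in this ball reach $B_{1/2}$ inside some $B_R$ with a uniform probability. Now (b) follows from (a).
\end{proof}

In the next proof, a maximal function argument replaces the usual covering lemma. The error $\vartheta$ will absorb sources and long jumps.

\begin{proposition}\label{Gro}
Let $D\ni0$ be bounded and open, and let $K$ be a compact subset of the interior of $\cR(0,D)$. Let $u\geq0$ be Borel and $\vartheta\geq0$. Suppose that for each $z\in D$ some admissible process from $z$ satisfies
\begin{align}
\mE u(Z_\tau)\leq u(z)+\vartheta\quad\text{for all stopping times }\tau\leq\tau_D.\label{Sh}
\end{align}
Then, with $C,\eps>0$ independent of $u$ and $\vartheta$,
$$
|\{u\geq s\}\cap K|\leq C\big((u(0)+\vartheta)/s\big)^\eps,\qquad s>0.
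$$
\end{proposition}

\begin{proof}
We may assume that $s=1$ and $m:=|\{u\geq1\}\cap K|>0$. Let $K_r$ be the $r$-neighbourhood of $K$, with $K_0=K$. Fix $s_0\in(0,1]$ such that $\overline{K_{2s_0}}\subset\cR(0,D)$. Let $J=\lceil C_1\log(2+1/m)\rceil$, with a large $C_1$. It suffices to show that $u(0)+\vartheta\geq c\kappa^{2J}$, so we may assume $\vartheta\leq\kappa^{2J+1}$.

Given $z$ and $r_0$, define a chain of balls $\mathsf B_i=B(z_i,r_i)$ by
$$
z_0=z,\qquad r_i=2^ir_0,\qquad z_{i+1}=z_i\delta_{r_i}g.
$$
Then $\mathsf B_i\subset B(z,Rr_i)$ and $B(z_i,Rr_i)\subset B(z,2Rr_i)$. Suppose that $r_i\leq1$ and $B(z,2Rr_i)\subset D$. By Lemma \ref{Den}(b) and \eqref{Sh}, for $j\leq2J$,
\begin{align}
|\{u<\kappa^j\}\cap\mathsf B_i|\leq\eta|\mathsf B_i|\quad\Longrightarrow\quad u\geq\kappa^{j+1}\text{ on }\mathsf B_{i+1}.\label{Ch}
\end{align}

Put $\varrho=s_0/(2RJ)$ and $E_j=\{u\geq\kappa^j\}\cap K_{js_0/J}$. These sets increase with $j$. Let $c_1>0$ be small, and choose $C_1$ so that $(1+c_1)^Jm>|K_{s_0}|$. Then for some $j<J$ the set $\Gamma=E_{j+1}\setminus E_j$ satisfies $|\Gamma|\leq c_1|E_j|$. Lebesgue measure is doubling, so the weak $(1,1)$ maximal inequality and the differentiation theorem hold. If $c_1$ is small enough, there is thus a density point $z\in E_j$ of $E_j$ with
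$$
|\Gamma\cap B(z,r)|\leq\eta R^{-Q}|B_r|\quad\text{for all }r>0.
$$

Start a chain at $z$ with $r_0=2^{-i_0}\varrho$, where $i_0\geq1$ is so large that the hypothesis of \eqref{Ch} holds for $i=0$. If it holds for some $i<i_0$, then $\mathsf B_{i+1}\subset E_{j+1}$. Therefore
$$
\{u<\kappa^j\}\cap\mathsf B_{i+1}\subset\Gamma\cap B(z,Rr_{i+1}),
$$
and the hypothesis holds for $i+1$, with the {\it same} $j$. By induction, $E_{j+1}$ contains a ball of radius $\varrho$.

Start a second chain from this ball and apply \eqref{Ch} $\lfloor\log_2J\rfloor$ times, now raising $j$ by one at each step. We obtain $u\geq\kappa^{2J}$ on a ball in $K_{2s_0}$ of radius at least $s_0/(4R)$. This ball contains one of finitely many fixed balls centred in $\cR(0,D)$. Lemma \ref{Sup} and \eqref{Sh} give $u(0)+\vartheta\geq c\kappa^{2J}$.
\end{proof}

{\bf Proof of Theorem \ref{Main}}: (i) Let $\omega(m)$ be the supremum of $\mu(E)$ over Borel sets with $|E|\leq m$ and admissible processes from $0$. By Theorem \ref{Ent}, $\omega(0+)=0$.

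Let $\eta\in(0,1)$ and let $E$ be open with $|E|\leq\eta|B_1|$. For $z\in E$, let $r(z)\leq1$ be the largest $r$ with $|E\cap B(z,r)|\geq\eta|B_r|$. Equality holds at $r=r(z)$. By Vitali's covering lemma, $E'=\bigcup_{z\in E}B(z,r(z))$ satisfies $|E'|\leq5^Q|E|/\eta$.

Fix a compact $F\subset E$ and put $\tau_0'=0$. Let $\tau_i$ be the first time $t\geq\tau'_{i-1}$ with $Z_t\in F$, let $r_i=r(Z_{\tau_i})$, and let $\tau_i'$ be the next exit time from $B(Z_{\tau_i},r_i)$. Since $r$ is bounded below on $F$, we have $\tau_i\to\infty$. By \eqref{Sc} and \eqref{Ex}, on $\{\tau_i<\infty\}$,
\begin{gather*}
\mE\Big(\int_{\tau_i}^{\tau_i'}\e^{-t}1_E(Z_t)\dif t\,\Big|\,\sF_{\tau_i}\Big)\leq\e^{T_1}\omega(\eta|B_1|)\,r_i^2\e^{-\tau_i},\\
\mE\Big(\int_{\tau_i}^{\tau_i'}\e^{-t}1_{E'}(Z_t)\dif t\,\Big|\,\sF_{\tau_i}\Big)\geq c\,r_i^2\e^{-\tau_i}.
\end{gather*}
Fix $\eta$ with $\e^{T_1}\omega(\eta|B_1|)\leq c/2$. Summing over $i$ gives $\mu(F)\leq\mu(E')/2$. By regularity of the measures, $\omega(m)\leq\omega(Cm)/2$ for all small $m$.

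Hence $\omega(m)\leq Cm^\gamma$ for some $\gamma>0$. For $p>Q\vee\gamma^{-1}$,
$$
\int|f|\dif\mu\leq\int_0^\infty1\wedge C(\|f\|_p/s)^{p\gamma}\dif s\leq C\|f\|_p.
$$
Other starting points follow by left translation.

(ii) Take a closed ball $K'$ in the interior of $\cR(0,B_{1/2})$, and let $K$ be the concentric closed ball of half the radius. Choose $r_0\in(0,1/2]$ with $z^{-1}K\subset K'$ for $z\in B_{r_0}$. Apply Proposition \ref{Gro} to $y\mapsto v(zy)$. We obtain $c_0>0$ such that every $v\geq0$ satisfying \eqref{Sh} in $B_1$ has the property
\begin{align}
|\{v\geq1/2\}\cap K|\geq|K|/2\quad\Longrightarrow\quad v\geq2c_0-\vartheta\ \text{ on }B_{r_0}.\label{Osc}
\end{align}

We shall choose small $\rho,\epsilon_0>0$ and $\beta\leq1/2$. By translation, a fixed dilation and normalization, it suffices to prove that
\begin{align}
\osc_{B_{\rho^k}}u\leq\rho^{k\beta}\quad(k\in\mZ)\qquad\text{if }\|u\|_\infty\leq1/2\text{ and }\|f\|_p\leq\epsilon_0.\label{Ind}
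\end{align}
This is clear for $k\leq0$. Assume it up to some $k\geq0$, and put $v=\rho^{-k\beta}(u\circ\delta_{\rho^k}-\inf_{B_{\rho^k}}u)$. Then $0\leq v\leq1$ on $B_1$. Outside $B_1$, both $v^-(y)$ and $(1-v)^-(y)$ are at most $(\|y\|/\rho)^\beta$. Moreover, $v$ is a solution in $B_1$ whose source has norm at most $\rho^{k(2-\beta-Q/p)}\epsilon_0\leq\epsilon_0$.

Let $r=\rho/r_0\leq1/2$. For a process started in $B_r$ and $\tau\leq\tau_{B_r}\leq2T_1r^2$, \eqref{Ex} gives $P(\|Z_\tau\|\geq s)\leq Cr^2/s$ for $s\geq1$. Together with (i), this shows that $v^+$ and $(1-v)^+$ satisfy \eqref{Sh} in $B_r$ with $\vartheta=C(\rho^{3/2}+\epsilon_0)$.

Fix $\rho,\epsilon_0$ so that $\vartheta\leq c_0$. One of the two functions is at least $1/2$ on half of $\delta_rK$. By \eqref{Osc}, rescaled by $r$, we get $\osc_{B_\rho}v\leq1-c_0$. If $\beta$ is so small that $1-c_0\leq\rho^\beta$, this proves \eqref{Ind} for $k+1$.

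(iii) We may assume $z=0$. The first inequality follows by integrating the bound of Proposition \ref{Gro}, with the exponent halved.

Let $\alpha=2$. Choose an open $O\supset K$ whose closure lies in the interior of $\cR(0,D)$, and let $\eps$ be the exponent of Proposition \ref{Gro} for $\overline O$. Put $\mathsf d(y)=1\wedge\mathrm{dist}(y,O^c)$ and $\nu=Q/\eps$. By (ii), $u$ is continuous in $D$, so $\mathsf d^\nu u$ attains its maximum on $\overline O$ at some $y_0$. We may assume that this maximum is positive.

Let $M=u(y_0)$ and $r=c\,\mathsf d(y_0)$, where $(1-c)^{-\nu}=5/4$. Then $v=5M/4-u$ is nonnegative on $\overline{B(y_0,r)}$. If $|\{u>M/2\}\cap B(y_0,r)|\leq\eta|B_r|$, then Lemma \ref{Den}(a) and continuity of paths give $M/4=v(y_0)\geq3M/8$, which is false. So Proposition \ref{Gro} yields
$$
\eta|B_r|\leq C(u(0)/M)^\eps.
$$
That is, $\mathsf d(y_0)^\nu M\leq Cu(0)$, and the Harnack inequality follows.\qed

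\section{Strong Feller property of degenerate SDEs with measurable coefficients}

Let $a:\mG\times\mS\to[\Lambda^{-1},\Lambda]$ and $b:\mG\to\mR^d$ be Borel, with $|b|\leq\Lambda1_{\{\alpha>1\}}$. Put
$$
\cA\psi(z)=(\cL_{a(z,\cdot)}+b(z)\cdot A)\psi(z).
$$
A {\it strong Markov solution} is a Borel strong Markov family $(P_z)_{z\in\mG}$ such that, under $P_z$, the process starts at $z$ and is admissible with $a_t=a(Z_t,\cdot)$ and $b_t=b(Z_t)$. For $s\leq t$ and a function $\phi$ on $\mR^{d'}$, let $P_{s,t}\phi(x)$ be the $P_{(s,x)}$-expectation of $\phi$ at the spatial component of $Z_{t-s}$. We make no claim of uniqueness in law; the estimate below holds for every such family.

\begin{theorem}\label{SF}
Assume {\bf (H)}.
\begin{enumerate}[(i)]
\item Every strong Markov solution is strong Feller. More precisely, for bounded Borel $\phi$ and $s<t$,
$$
|P_{s,t}\phi(x)-P_{s,t}\phi(x')|\leq C\big((t-s)\wedge1\big)^{-\beta/2}\|(s,x)^{-1}(s,x')\|^\beta\|\phi\|_\infty.
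$$
\item A strong Markov solution exists.
\item Let $D$ be bounded and open. Let $u$ be bounded and Borel on $\mG$ and of class $C^2$ near $\overline D$. If $\cA u=-f$ almost everywhere in $D$, then $u$ is a solution in $D$ with source $f$. In particular, Theorem \ref{Main} applies to $u$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Put $u(s,x)=P_{s,t}\phi(x)$ for $s\leq t$, and $u=0$ otherwise. By the strong Markov property, $u$ is a solution with source $0$ in the ball about $(s,x)$ of radius $c\sqrt{(t-s)\wedge1}$. Rescale and apply Theorem \ref{Main}(ii). Outside the ball of half that radius the asserted bound is trivial. This argument also gives a modulus of continuity jointly in $(s,x)$.

(ii) Mollify $a$ and $b$ in $z$, to get $a^k,b^k$ and operators $\cA^k$. Each $\cA^k$ is the generator of an SDE with locally Lipschitz coefficients. For $\alpha<2$ its jumps are $z\mapsto z\exp(a^k(z,\theta)^{1/\alpha}s\,\theta\cdot A)$, where $(s,\theta)\in\mR\times\mS$ has intensity $|s|^{-1-\alpha}\dif s\dif\theta$. The proof of \eqref{Ex} excludes explosion. We thus obtain strong Markov solutions $(P_z^k)$, with the same $\Lambda$.

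By (i) and \eqref{Ex}, for $\phi\in C_c^\infty(\mR^{d'})$ the functions $P^k_{s,t}\phi(x)$ are locally equicontinuous in $(s,t,x)$ on $\{s<t\}$. By \eqref{Sc}, \eqref{Ex} and Aldous' criterion, the laws $P_z^k$ are tight, locally uniformly in $z$, and their limits have no fixed times of discontinuity. Along a subsequence, $P^k_{s,t}\phi$ therefore converges locally uniformly for all $\phi\in C_b$. The finite-dimensional distributions converge too, so $P^k_z\to P_z$ for every $z$. The limit family is Markov, has c\`adl\`ag paths (continuous if $\alpha=2$), and its semigroup preserves $C_b(\mG)$. It is therefore strong Markov.

Estimate \eqref{Kry} holds uniformly in $k$, so it also holds under $P_z$. For $\psi\in C_c^\infty$ we have $\cA^k\psi\to\cA\psi$ boundedly and in $L^p_{\rm loc}$. By \eqref{Kry} and \eqref{Ex}, the functions $\cA^k\psi$, $k\geq m$, and $\cA\psi$ may be replaced in \eqref{Dy} by the bounded continuous function $\cA^m\psi$. The resulting error in $L^1$ tends to zero as $m\to\infty$, uniformly in $k$. Letting $k\to\infty$ and then $m\to\infty$ proves \eqref{Dy} under $P_z$.

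(iii) Use the family from (ii). Formula \eqref{Dy}, stopped at $\tau\leq\tau_D$, extends by approximation to $C_c^2$. By the monotone class theorem it also extends to bounded Borel functions vanishing near $\overline D$. Hence it holds for $u$. By \eqref{Kry}, the process spends no time in the null subset of $D$ where $\cA u\neq-f$. This gives \eqref{Sol}.
\end{proof}

\medskip

{\bf Example 1:} Consider \eqref{Kin} with bounded Borel $\sigma,\sigma^{-1},b$, where $b=0$ if $\alpha\leq1$. By \eqref{Sig}, Theorem \ref{SF} applies. The process it provides is a weak solution, driven by $L_t=\int_0^t\sigma^{-1}(\dif V_s-b\,\dif s)$. With $\beta'=\alpha\beta/2$, every strong Markov solution satisfies, for $0<t\leq1$,
$$
|P_{0,t}\phi(x,v)-P_{0,t}\phi(x',v')|\leq C\|\phi\|_\infty\left(\frac{|x-x'|^{1/(1+\alpha)}+|v-v'|}{t^{1/\alpha}}\right)^{\beta'}.
$$
For $\alpha=2$, the change of variables $(t,x)\mapsto(-t,-x)$ gives the H\"older estimate for classical solutions of
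$$
\p_tu+v\cdot\nabla_xu=\sum_{i,j}a_{ij}(t,x,v)\p_{v_i}\p_{v_j}u+b(t,x,v)\cdot\nabla_vu+f,
$$
and the Harnack inequality when $f=0$. Here $(a_{ij})$ is any bounded, measurable, uniformly elliptic matrix.

The same conclusions hold for the chain $\dif X^1=b\,\dif t+\sigma\dif L$, $\dif X^{i+1}=X^i\dif t$, $1\leq i<m$. If $\mathsf M$ is the matrix of its linear drift, the group law is $(t,x)(s,y)=(t+s,\e^{s\mathsf M}x+y)$, and $x^i$ has dilation exponent $2/\alpha+2(i-1)$.

\medskip

{\bf Example 2:} Let $A_1,\dots,A_d$ be the horizontal generators of a Carnot group, for instance the Heisenberg group. The product of this group with the time axis satisfies {\bf (H)} with $A_0=\p_t$. Take $\alpha=2$ and consider
$$
\sum_{i,j}a_{ij}(x)A_iA_ju=0
$$
in a connected open set $\Omega$, where $(a_{ij})$ is symmetric, bounded, measurable and uniformly elliptic. By Chow's theorem, $\cR((0,x_0),(-1,1)\times\Omega')=[0,1)\times\Omega'$ for every connected open $\Omega'\ni x_0$. So $C^2$ solutions satisfy interior H\"older estimates, and nonnegative ones satisfy $\sup_Ku\leq Cu(x_0)$ for compact $K\subset\Omega$ and $x_0\in\Omega$. The constants depend on $(a_{ij})$ only through its ellipticity bounds.

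\end{document}
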